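# Approximation of algebraic points on curves by points of bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schmidt proved in 1970 that a real algebraic number of degree greater than $d$ is approximated by algebraic numbers of degree at most $d$ with exponent exactly $d+1$. We solve the corresponding problem on a curve of arbitrary genus $g$ over $\mathbf Q$. We compute the exponent of Mahler type for every $d$ and every algebraic point, with no hypothesis on the Mordell–Weil rank. If the curve has a rational point and $d\ge 2g+1$, a real point of degree greater than $d$ has exponent $d+1-g$, in Mahler's sense and in Koksma's. For $d\ge 3g+3$, a non-real point of large degree has half this exponent, unless an involution of the curve sends it to its complex conjugate. The main tool is a Subspace Theorem for sheaves on an abelian variety, which reduces the approximation problem to linear algebra in a single linear system.

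## 1. Introduction

Roth's Theorem says that a real algebraic irrational is approximated by rational numbers with exponent $2$. For approximation by algebraic numbers of degree at most $d$, Wirsing [21] obtained the upper bound $2d$. Schmidt [17] found the exact exponent, which is $d+1$ if the target has degree greater than $d$. Non-real targets were studied by Bugeaud and Evertse [4].

The same question can be asked on any smooth, projective, geometrically integral curve $C$ over $\mathbf Q$. Let $g$ be its genus. Fix a Weil height $h\ge1$ attached to a $\mathbf Q$-divisor of degree one defined over $\mathbf Q$, and a Riemannian distance $\mathrm{dist}\le 1$ on $C(\mathbf C)$. For an algebraic point $P$ and for $\xi\in C(\mathbf C)$, put
$$H(P)=\exp(\deg P\cdot h(P)),\qquad \Delta(P,\xi)=\prod_{P'}\mathrm{dist}(P',\xi),$$
where $P'$ runs through the conjugates of $P$. We consider two exponents.

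- $\omega_d(\xi)$ is the supremum of the $\omega\ge0$ such that $0<\Delta(P,\xi)\le H(P)^{-\omega}$ for infinitely many $P$ of degree at most $d$.
- $\omega_d^*(\xi)$ is defined in the same way, with $\mathrm{dist}(P,\xi)$ in place of $\Delta(P,\xi)$.

An empty supremum is $0$. The exponents do not depend on our choices, and $\omega_d^*\le\omega_d$. On the projective line they correspond to $w_d+1$ and $w_d^*+1$, where $w_d$ and $w_d^*$ are the exponents of Mahler and Koksma.

Let $\xi$ be algebraic. Song and Tucker [19] deduced from an inequality of Vojta [20] that Wirsing's bound $2d$ holds on every curve. The theorem of Evertse and Ferretti, in the form given by Levin [13], can be applied to subvarieties of the symmetric power $C^{(d)}$ and gives $d+1$. Neither bound involves the genus.

If the Jacobian has finitely many rational points, then the points of degree at most $d$ lie in finitely many linear systems, and Schmidt's Subspace Theorem settles the question. Otherwise the linear system moves with $P$, and its height may be comparable to that of $P$. The theorem of Ru and Vojta [16] on moving targets of small height does not cover this.

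We show that moving the linear system gains nothing: $\omega_d(\xi)$ is always attained within a fixed linear system. This yields a formula for all $C$, $d$ and algebraic $\xi$. For example, on any elliptic curve over $\mathbf Q$, a real algebraic point of degree greater than $d\ge3$ has $\omega_d=\omega_d^*=d$.

Our main tool, Theorem 4, is an inequality of the kind predicted by Vojta's conjecture. The closest earlier work is that of Levin [14], who proved the conjecture for blow-ups of abelian surfaces, and so for $C^{(2)}$ when $g=2$. As reported in [14], two proofs of the general conjecture were announced in December 2026. We use neither. Our arguments build on those of Faltings [9] and of Faltings and Wüstholz [11].

## 2. Main results

We begin with real points.

**Theorem 1.** *Assume that $C(\mathbf Q)\neq\emptyset$ and $d\ge 2g+1$. Let $\xi\in C(\mathbf R)$ be algebraic of degree greater than $d$. Then*
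$$\omega_d(\xi)=\omega_d^*(\xi)=d+1-g .$$

For non-real points the answer also depends on the automorphisms of $C$.

**Theorem 2.** *Assume that $C(\mathbf Q)\neq\emptyset$ and $d\ge 3g+3$. Let $\xi$ be a non-real algebraic point of degree greater than $d^2$.*

**(i).** *If no involution of $C$ over $\mathbf Q$ sends $\xi$ to $\bar\xi$, then $\omega_d(\xi)=\omega_d^*(\xi)=(d+1-g)/2$.*

**(ii).** *If there is such an involution $\tau$, then it is unique. With $g'$ the genus of $C/\tau$, we have*
$$\omega_d(\xi)=\omega_d^*(\xi)=\max\Big\{\frac{d+1-g}2,\ \Big\lfloor \frac d2\Big\rfloor+1-g'\Big\}.$$

For even $d$, the value in (ii) exceeds the value in (i) by a quarter of the number of fixed points of $\tau$.

Both theorems come from a general formula. Let $L$ be a line bundle on $C$ over $\mathbf Q$. The values $f(\xi)$, for $f\in H^0(C,L)$, form a $\mathbf Q$-subspace $E(L,\xi)$ of the fibre $L_\xi\simeq\mathbf C$. Let $\rho(L,\xi)$ be its dimension, and $t(L,\xi)$ the largest dimension of its intersection with a real line through $0$.

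Let $\mathcal L_d(\xi)$ be the set of base-point-free $L$ of degree at most $d$ such that some non-zero element of $H^0(C,L)\otimes\mathbf R$ vanishes at $\xi$.

**Theorem 3.** *For every curve $C$, every $d\geq 1$ and every algebraic point $\xi\in C(\mathbf C)$,*
$$\omega_d(\xi)=\max_{L\in\mathcal L_d(\xi)}\ \max\Big\{\frac{\rho(L,\xi)}2,\ t(L,\xi)\Big\},$$
*the right-hand side being $0$ if $\mathcal L_d(\xi)$ is empty.*

The invariant $t$ is taken from Bugeaud and Evertse. For $C=\mathbf P^1$ and non-real $\xi$ with $\deg\xi>d\ge2$, the formula is contained in Theorem 4 of [4].

## 3. A Subspace Theorem over abelian varieties

Let $K$ be a number field and $S$ a finite set of places. We normalize the absolute values so that $\sum_v\log\max_j|y_j|_v$ is the absolute height. Fix a non-principal ultrafilter on $\mathbf N$. Limits in $n$, and the words "almost all $n$", refer to it. A sequence of points on a variety is *generic* if every proper closed subset contains only finitely many of its terms.

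Let $A$ be an abelian variety over $K$, possibly zero. Let $\mathcal V\ne0$ be a torsion-free coherent sheaf on $A$ with generic fibre $V$, and let
$$\pi:\mathbf P(\mathcal V)=\mathrm{Proj}\,\mathrm{Sym}\,\mathcal V\to A$$
be the projection. Take points $x_n\in\mathbf P(\mathcal V)(K)$ and reals $h_n\to\infty$. We assume that $(\pi(x_n))$ is generic in $A$, and that an ample height of $x_n$ is $O(h_n)$.

For a line bundle $E$ on $\mathbf P(\mathcal V)$ and for $\ell\in V$, put
$$\gamma(E)=\lim\frac{h_E(x_n)}{h_n},\qquad \nu_v(\ell)=\lim\frac{-\log\|\ell(x_n)\|_v}{h_n},$$
where $\|\cdot\|_v$ is a metric on $\mathcal O(1)$. Line bundles on $A$ are identified with their pull-backs.

For each $v\in S$, choose a basis $(\ell_{v,j})$ of $V$ and reals $c_{v,j}\le\nu_v(\ell_{v,j})$. We filter $V$ by the spaces $\langle\ell_{v,j}:c_{v,j}\ge c\rangle$. For subspaces $U'\subsetneq U\subset V$, let $\mathrm{wt}_v(U/U')$ be the sum of the jumps of the induced filtration, counted with multiplicity. Put
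$$\mu(U/U')=\frac{\gamma\big(\det((\mathcal V\cap U)/(\mathcal V\cap U'))\big)+\sum_{v\in S}\mathrm{wt}_v(U/U')}{\dim U/U'},\qquad \mu_{\min}(U)=\inf_{U'}\mu(U/U').$$
The Harder–Narasimhan formalism applies to this slope [5, Chapter 4].

**Theorem 4.** **(i).** *We have $\nu_v(\varphi\ell)=\nu_v(\ell)$ for $\varphi\in K(A)^*$. The minimum of $\nu_v$ on any spanning set of $V$ is $0$.*

**(ii).** *Let $U\subset V$ be a subspace containing some $\ell$ with $\ell(x_n)\ne0$ for almost all $n$. Then*
$$\gamma(\mathcal O(1))\ge\mu_{\min}(U).$$

Part (i) is a form of Faltings' approximation theorem [9]. For $A=0$, part (ii) is a form of the Subspace Theorem [11].

We record a by-product. For a point $Q$ on a curve $C$, write $X_Q$ for the divisor $Q+C^{(d-1)}$ on $C^{(d)}$.

**Corollary 1.** *Let $C$ be a curve over $K$, let $Q_1,\dots,Q_l\in C(K)$ be distinct, and let $\varepsilon>0$. Then, for $Z\in C^{(d)}(K)$ outside a proper closed subset,*
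$$\sum_{i=1}^l m_S(X_{Q_i},Z)+h_{K_{C^{(d)}}}(Z)\le\varepsilon h(Z)+O(1).$$

Here $m_S$ is the proximity function and $h$ is an ample height. This is a case of Vojta's conjecture, so it also falls under the announcements mentioned in the Introduction.

## 4. Deduction of Theorems 1 and 2 from Theorem 3

Given $L$, we fix a lattice $\Gamma$ in $H^0(C,L)$, a norm on $\Gamma\otimes\mathbf R$, and a local coordinate and a trivialization of $L$ at $\xi$. The first lemma does not use Theorem 3.

**Lemma 4.1.** *If $\deg L\le d$ and $\varepsilon>0$, then $|f(\xi)|\gg\|f\|^{1-\omega_d(\xi)-\varepsilon}$ for all $f\in\Gamma$ with $f(\xi)\ne0$.*

**Proof:** We may assume that $f$ is primitive. Write its divisor as a sum of closed points $P_j$. Functoriality of local and global heights, applied to $|L|\subset C^{(\deg L)}$, gives
$$\prod_j\Delta(P_j,\xi)\asymp|f(\xi)|/\|f\|,\qquad \prod_jH(P_j)\asymp\|f\|.\tag{4.1}$$
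Now multiply the inequalities $\Delta(P_j,\xi)\gg H(P_j)^{-\omega_d(\xi)-\varepsilon}$. ∎

**Lemma 4.2.** *Put $s=1$ if $\xi$ is real and $s=2$ otherwise, and put $r=d+1-g$. Assume that $C(\mathbf Q)\ne\emptyset$, $d\ge2g+s$, $\deg\xi>d$ and $\omega_d(\xi)\le r/s$. Then $\omega_d^*(\xi)\ge r/s$.*

**Proof:** Take $L$ of degree $d$. Then $\Gamma$ has rank $r$, and no non-zero element of $\Gamma$ vanishes at $\xi$. By Riemann–Roch, the map $f\mapsto f(\xi)$ has real rank $s$ on $\Gamma\otimes\mathbf R$, and some real section has a simple zero at $\xi$. So there are real coordinates on $\Gamma\otimes \mathbf R$ of which $s$ describe $f(\xi)$ and a further one is $\mathrm{Re}f'(\xi)$ or $\mathrm{Im}f'(\xi)$.

The convex body $\|f\|\le X$, $|f(\xi)|\le X^{1-r/s}$ has volume $\asymp1$. By Lemma 4.1 its first minimum is $\gg X^{-\varepsilon}$. By Minkowski's Theorem its last minimum is then $\ll X^{r\varepsilon}$. Take $r$ independent lattice points realizing the minima, and expand their determinant in the above coordinates. One of them must satisfy
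$$\|f\|\ll X^{1+r\varepsilon},\qquad 0<|f(\xi)|\ll X^{1-r/s+r\varepsilon},\qquad |f'(\xi)|\gg X^{1-r^2\varepsilon}.$$
For small $\varepsilon$ and large $X$, Rouché's Theorem gives a zero $P$ of $f$ with $0<\mathrm{dist}(P,\xi)\ll X^{-r/s+2r^2\varepsilon}$. By (4.1), $H(P)\ll X^{1+r\varepsilon}$. Let $X\to\infty$ and then $\varepsilon\to0$. ∎

**Proof of Theorem 1:** A line bundle of degree at most $d$ has at most $\max\{d+1-g,g\}=d+1-g$ independent sections. So Theorem 3 gives $\omega_d(\xi)\le d+1-g$, and Lemma 4.2 applies. ∎

**Proof of Theorem 2:** A non-trivial automorphism of $C$ has at most $2g+2$ fixed points. Hence at most one involution over $\mathbf Q$ sends $\xi$ to $\bar\xi$.

We always have $\rho(L,\xi)\le d+1-g$. Suppose that $t=t(L,\xi)>(d+1-g)/2$ for some $L$ of degree at most $d$. Then $t>d/3+1$. Choose $t$ sections whose values at $\xi$ are independent over $\mathbf Q$ and lie on a real line. They define a map $C\to\mathbf P^{t-1}$ under which $\xi$ and $\bar\xi$ have the same image.

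Let $C'$ be the normalization of the image curve, and $l$ the degree of $C\to C'$. The image is non-degenerate of degree at most $d/l$. So $t-1\le d/l$, which forces $l\le2$. By the genus formula for a plane projection, at most $d^2$ points of $C$ lie above singular points of the image. This set is Galois stable, so it does not contain $\xi$.

Therefore $\xi$ and $\bar\xi$ have the same image in $C'$. It follows that $l=2$ and $C'=C/\tau$, with $\tau(\xi)=\bar\xi$. Since $2g'\le g+1$, we have $\lfloor d/2\rfloor\ge2g'+1$, and Riemann–Roch on $C'$ gives $t\le\lfloor d/2\rfloor+1-g'$. Theorem 3 now yields the upper bounds in (i) and (ii).

If the asserted value is $(d+1-g)/2$, the lower bound follows from Lemma 4.2. Otherwise $\tau$ exists. The image of $\xi$ on $C/\tau$ is real, of degree greater than $d/2$, and the quotient map is unramified at $\xi$. Apply Theorem 1 to this image, in degree $\lfloor d/2\rfloor$. Each approximant $P'$ lifts to a point $P$ of degree at most $d$, at comparable distance from $\xi$, with $\log H(P)\le(1+o(1))\log H(P')$. This gives the lower bound. ∎

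## 5. Deduction of Theorem 3 from Theorem 4

We recall some facts about symmetric powers; see [18] and [1, Chapter VII]. Suppose that $C$ has a point $Q_0$ over $K$, and normalize the Poincaré bundle along $Q_0$. There is a coherent sheaf $\mathcal P_d$ on $\mathrm{Pic}^d(C)$ whose fibre at $L$ is dual to $H^0(C,L)$, and
$$C^{(d)}=\mathbf P(\mathcal P_d),\qquad \mathcal O(1)=\mathcal O(X_{Q_0}).$$
The bundle $\mathcal O(1)$ is ample.

Evaluation at $Q\in C(K)$ is a map $\mathcal N_Q\to\mathcal P_d$, where $\mathcal N_Q$ is a numerically trivial line bundle. The resulting section on $C^{(d)}$ has divisor $X_Q$. We write $\ell_Q$ for the image of a non-zero rational section of $\mathcal N_Q$ on the subvariety under consideration. By Theorem 4 (i), $\nu_v(\ell_Q)$ can be computed with a Weil function for $X_Q$.

Put $u(L)=\max\{\rho(L,\xi)/2,\,t(L,\xi)\}$.

**Lemma 5.1.** *We have $\omega_d(\xi)\ge u(L)$ for every $L\in\mathcal L_d(\xi)$.*

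**Proof:** As $L$ is base-point-free, $u(L)\ge1$. If $u(L)>1$, the box principle gives infinitely many $f\in\Gamma$ with $0<|f(\xi)|\ll\|f\|^{1-u(L)}$.

If $u(L)=1$, the map $E(L,\xi)\otimes\mathbf R\to L_\xi$ is injective. Since a non-zero real section vanishes at $\xi$, so does a non-zero $f_1\in\Gamma$. We then take $f=f_0+Nf_1$, with $f_0(\xi)\ne0$ and $N\to\infty$. In both cases Lemma 4.1 gives the result. ∎

**Lemma 5.2.** *If $0<\omega<\omega_d(\xi)$, then $\omega\le u(L)$ for some $L\in\mathcal L_d(\xi)$.*

**Proof:** Take distinct points $P_n$ with $0<\Delta(P_n,\xi)\le H(P_n)^{-\omega}$. After decreasing $d$, we may assume that they all have degree $d$. Let $x_n\in C^{(d)}(\mathbf Q)$ be the sum of the conjugates of $P_n$. Put $L_n=\mathcal O(x_n)$ and $h_n=\log H(P_n)$. Let $K\subset\mathbf C$ be a Galois number field, with group $G$, over which $\xi$ is rational.

Passing to a subsequence, we may assume that $(L_n)$ is generic in a subvariety $A$ of $\mathrm{Pic}^d(C)_K$. By Faltings' theorem [10], $A$ is a translate of an abelian subvariety, and we choose an origin in $A(K)$. Let $\mathcal V$ be the restriction of $\mathcal P_d$ to $A$, modulo torsion. Discarding finitely many $n$, we are in the situation of Section 3, with $\gamma(\mathcal O(1))=1$.

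Let $S$ be the set of archimedean places. For $\sigma\in G$, let $T_\sigma\subset V$ be the span of $\ell_{\sigma^{-1}\xi}$ and $\ell_{\sigma^{-1}\bar\xi}$. As $x_n$ is defined over $\mathbf Q$, at the place $v$ given by $\sigma$ we have
$$\nu_v\ge\omega\,[K_v:\mathbf R]/|G|\quad\hbox{on }T_\sigma .$$
We give this weight to a basis of $T_\sigma$, and weight $0$ to a complementary set of vectors.

By Theorem 4 (i), $T_1\ne V$. So for almost all $n$, a non-zero real section of $L_n$ vanishes at $\xi$. The section defining $x_n$ does not vanish there, whence $h^0(L_n)\ge2$. Since $x_n$ is irreducible over $\mathbf Q$, the bundle $L_n$ has no base points. Thus $L_n\in\mathcal L_d(\xi)$.

Apply Theorem 4 (ii) to $U=\sum_\sigma T_\sigma$. Every torsion-free quotient of $\mathcal V\cap U$ contains a subsheaf of full rank which is a direct sum of bundles $\mathcal N_Q$. So its determinant has $\gamma\ge0$. Hence there is $U'\subsetneq U$ with
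$$1\ \ge\ \frac{\omega}{|G|\dim U/U'}\sum_{\sigma\in G}\dim\,(T_\sigma+U')/U'.\tag{5.1}$$

Specialize at $L_n$, for an $n$ at which all these dimensions are preserved. Then $U$ becomes the dual of $E\otimes K$, where $E=E(L_n,\xi)$. For a subspace $F$ of $E\otimes K$, put
$$w(F)=\frac1{|G|}\sum_\sigma\mathrm{rank}(T_\sigma|_F).$$
By (5.1), the minimum of $w(F)/\dim F$ over $F\neq0$ is at most $1/\omega$.

The function $w$ is submodular and $G$-invariant. So the sum $F$ of all minimizing subspaces is minimizing, and it is defined over $\mathbf Q$. For such $F$, every rank in the sum equals the dimension of the real span of $F\cap E$ in $L_{n,\xi}$. If this is $1$, then $\omega\le\dim F\le t(L_n,\xi)$. If it is $2$, then $\omega\le\frac12\dim F\le\frac12\rho(L_n,\xi)$. ∎

Theorem 3 is the combination of Lemmata 5.1 and 5.2. ∎

**Proof of Corollary 1:** For $d<g$, the set $C^{(d)}(K)$ is not Zariski dense, by [10]. Let $d\ge g$ and $r=d+1-g$. Enlarging $K$ and adding points, we may assume $l\ge r$. Let $\mathcal V$ be $\mathcal P_d$ modulo torsion. It has rank $r$, and $K_{C^{(d)}}\equiv\det\mathcal V-r\,\mathcal O(1)$ numerically [1, Chapter VII].

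If the assertion fails, there is a generic sequence $(x_n)$ violating it. Take $h_n=h(x_n)$. Any $r$ of the $\ell_{Q_i}$ form a basis of $V$, because a general class of degree $g-1$ is not effective. For each $v$, choose the $r$ forms with the largest $\nu_v$, and take these values as the $c_{v,j}$. The other forms have $\nu_v=0$, by Theorem 4 (i).

Apply Theorem 4 (ii) to the first step $U$ of the Harder–Narasimhan filtration. Since $\mu_{\min}(U)\ge\mu(V)$, we get
$$r\gamma(\mathcal O(1))\ge\gamma(\det\mathcal V)+\sum_{v,j}c_{v,j},$$
which contradicts the choice of $(x_n)$. ∎

## 6. A consequence of the Product Theorem

We keep the sequence $(h_n)$. In the ultrapower of $K$, let $\Omega$ be the field of sequences $(y_n)$ with $\lim h(y_n)/h_n<\infty$. Let $k$ be the subfield on which this limit is $0$. (This construction comes from the theory of globally valued fields [2].) The formula $\nu_v(y)=\lim(-\log|y_n|_v)/h_n$ defines a valuation on $\Omega$ which is trivial on $k$. The field $K$ is algebraically closed in $k$, and $k$ is algebraically closed in $\Omega$.

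Let $x=(x_n)\in\mathbf P^p(\Omega)$, and let $Y$ be its Zariski closure over $k$. Then $Y$ is geometrically integral, and evaluation at $x$ embeds $k(Y)$ into $\Omega$.

Any finite collection of data over $k$ specializes, for almost all $n$, to data over $K$ of height $o(h_n)$. In particular, $Y$ gives geometrically integral varieties $Y_n\ni x_n$ with the same Hilbert polynomial. Taking limits of normalized heights defines a linear form $\gamma$ on $\mathrm{Pic}(Y)_{\mathbf Q}$. By the usual arguments for Weil heights, it is functorial, non-negative on effective classes, and zero on numerically trivial classes.

Let $\pi:Y\to A_k$ be a morphism. From now on, $H$ denotes a symmetric very ample bundle on $A$, with basis of sections $(\theta_j)$. For $m\ge2$, indices $\mathbf n=(n_1,\dots,n_m)$, and positive integers $s_1,\dots,s_m,N$, put
$$Y_{\mathbf n}=\prod_iY_{n_i},\qquad d_i=Ns_i^2,\qquad M^\pm_s=\sum_{i<m}(s_i\pi_i\pm s_{i+1}\pi_{i+1})^*H .$$
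For a class $E$ on $Y$, put $E_s=\sum_is_i^2\,\mathrm{pr}_i^*E$.

Statements about these objects are understood to hold for all $n_i$ in a suitable set of the ultrafilter, for all $s$, and for all $N$ sufficiently large and divisible in terms of $\mathbf n$ and $s$. Constants, including those implied by $\ll$, do not depend on $\mathbf n,s,N$.

Let $L=\mathcal O_Y(1)$, with coordinates $X_0,\dots,X_p$, which we may assume non-zero on $Y$. Fix $E\in\mathrm{Pic}(Y)_{\mathbf Q}$ and an integer $\lambda\ge1$. Put
$$D=E_s+\lambda M_s^-,\qquad G_i=L-E-\lambda\kappa_iH,$$
where $\kappa_1=\kappa_m=2$ and the other $\kappa_i$ equal $4$. We assume given generating sections for a multiple of each $G_i$. By the theorem of the cube,
$$N(L_s-D)=\sum_id_i\,\mathrm{pr}_i^*G_i+N\lambda M^+_s .$$
Taking one power of a generator for each summand, we obtain products $u_1,\dots,u_J$ which generate this bundle, with $J$ constant.

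Finally, fix a finite set $\Phi\subset k(Y)^*$ and a constant $c_1$. A *monomial* is a function
$$\prod_{i=1}^m\prod_{\varphi\in\Phi}\varphi(y_i)^{e_{i\varphi}},\qquad e_{i\varphi}\ge0,\quad\sum_\varphi e_{i\varphi}\le c_1d_i .$$
Its *$v$-weight* is $\sum_{i,\varphi}e_{i\varphi}\nu_v(\varphi)/d_i$.

**Proposition 6.1.** *Let $\beta_v$ $(v\in S)$ be reals. Suppose that $H^0(Y_{\mathbf n},ND)$ has a subspace of dimension $\gg\prod_id_i^{\dim Y}$ whose elements $\sigma$ have the following property: for all $j$ and all $v\in S$, the function $\sigma u_j/\prod_iX_0(y_i)^{d_i}$ is a $K$-linear combination of monomials of $v$-weight at least $\beta_v$. Then*
$$m\gamma(E)\ge\sum_{v\in S}\beta_v .$$

The proof follows the scheme of [9], [15] and [14]. The minimality of $Y$ replaces the usual induction on subvarieties.

The *index* of a function at a point of a product is the least value of $\sum_i|\tau_i|/d_i$ over the multi-indices $\tau=(\tau_1,\dots,\tau_m)$ of its non-zero Taylor coefficients. We use Faltings' Product Theorem in the following form. It follows from the version with heights in [8], by passing from a subvariety to a hypersurface through its Chow form and taking a norm to $K$.

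**Proposition 6.2.** *Given $m\geq 2$, $e\ge1$ and $\iota>0$, there is $c$ with the following property. Let $F\ne0$ be a multihomogeneous form over $K$ on $(\mathbf P^e)^m$, of multidegree $(d_i)$ with $d_i/d_{i+1}\ge c$. Suppose that $F$ has index at least $\iota$ at a rational point $(z_i)$. Then some $z_i$ is a zero of a non-zero form over $K$ of degree at most $c$ and of height at most $c\,(h(F)+\sum_jd_j)/d_i$.*

Put $e=\dim Y$. After adding linear combinations to the coordinates, we may assume that $(X_0:\dots:X_e)$ is a finite map $Y\to\mathbf P^e$. It is étale at $x_n$ for almost all $n$. We use the local parameters $t_j=X_j/X_0-(X_j/X_0)(x_n)$, for $1\le j\le e$.

**Lemma 6.3.** *Given finitely many $\varphi\in k(Y)^*$, there are a constant $c_2$ and reals $R_{n,v}\ge1$ such that, for almost all $n$, we have $\sum_v\log R_{n,v}\le c_2h_n$, and the Taylor coefficients $a_\tau$ of each $\varphi/\varphi(x_n)$ at $x_n$ satisfy $|a_\tau|_v\le R_{n,v}^{|\tau|}$.*

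**Proof:** Substitute $\varphi=\varphi(x)(1+w)$ in the minimal equation of $\varphi$ over $k(\mathbf P^e)$, and divide by the coefficient of $w$. We get a polynomial relation
$$w=\sum_{2|\alpha|+l\ge2}b_{\alpha,l}\,t^\alpha w^l,\qquad b_{\alpha,l}\in\Omega .$$
By induction, for $\tau\neq 0$ the coefficient $a_\tau$ is a polynomial in the $b_{\alpha,l}$ of degree at most $2|\tau|-1$, with non-negative integer coefficients. These coefficients have sum at most $c^{|\tau|}$, by the implicit function theorem applied with all $b_{\alpha,l}=1$. So we may take $R_{n,v}=\max(1,|b_{\alpha,l}|_v)^2$, times a constant at the archimedean places. ∎

**Proof of Proposition 6.1:** If $e=0$, then $\gamma$ and all weights vanish, and the result is clear. Let $e\ge1$ and fix $0<\iota<1$.

We choose $n_1,\dots,n_m$ successively, with $h_{n_{i+1}}/h_{n_i}$ large in terms of $\iota$. We then take $T_0$ very large, $s_i=\lfloor(T_0/h_{n_i})^{1/2}\rfloor$, and $N$ large, and put $T=NT_0$. Below, $o(1)$ denotes a quantity that can be made arbitrarily small by taking the $n_i$ in a suitable set of the ultrafilter, and then $T_0$ and $N$ large. Thus
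$$d_ih_{n_i}=(1+o(1))T,\qquad\sum_id_i=o(T).$$

Let $\mathbf x=(x_{n_1},\dots,x_{n_m})$. By the Mordell–Weil theorem, $\pi(x_n)/\sqrt{h_n}$ has a limit in $A(K)\otimes\mathbf R$, of Néron–Tate height $\gamma(H)$. All the vectors $s_i\pi(x_{n_i})/\sqrt{T_0}$ are close to this limit. So the point $u(\mathbf x)=(u_1(\mathbf x):\dots:u_J(\mathbf x))$ satisfies
$$\frac{h(u(\mathbf x))}{T}=\sum_i\gamma(G_i)+4\lambda(m-1)\gamma(H)+o(1)=m\gamma(L)-m\gamma(E)+o(1).\tag{6.1}$$

*The auxiliary functions.* Each $X_j$ satisfies a monic homogeneous equation over $k[X_0,\dots,X_e]$. Hence, on $Y_n$,
$$\max_{j\le p}|X_j|_v\le c_{n,v}\max_{j\le e}|X_j|_v,\qquad c_{n,v}\geq 1,\quad \sum_v\log c_{n,v}=o(h_n).\tag{6.2}$$
So the points of $Y_n$ at which $X_1/X_0,\dots,X_e/X_0$ are roots of unity form a Zariski dense set, of height uniformly $o(h_n)$.

Let $\mathcal M_0$ be the space of multihomogeneous forms of multidegree $(d_i)$ on $Y_{\mathbf n}$, divided by $\prod_iX_0(y_i)^{d_i}$. For $v\in S$, let $\mathcal M_v$ be the span of the monomials of $v$-weight at least $\beta_v$. These spaces have dimension $\ll\prod_id_i^e$. Choose a basis of $\mathcal M_0$ consisting of products of coordinates, and a basis of each $\mathcal M_v$ among its defining monomials. Consider the linear system
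$$F_j\in\mathcal M_0,\quad F_{j,v}\in\mathcal M_v,\qquad F_j=F_{j,v},\qquad F_ju_l=F_lu_j .$$
By hypothesis, the dimension of its solution space is at least a constant fraction of the number of unknowns.

The system is equivalent to its evaluations at general tuples of the points of small height just described. By the quadraticity of the Néron–Tate height, every such evaluation is a linear form of absolute height $o(T)$. So the solution space, which is defined over $K$, has height $o(T)$ times its dimension. The Bombieri–Vaaler form of Siegel's Lemma [3, Theorem 2.9.4] gives a non-zero solution over $K$ whose coefficient vector $\mathbf a$ has height $o(T)$.

*The index.* Choose $l$ with $u_l(\mathbf x)\ne0$. Then $F_j=F_lu_j/u_l$, so $F_l\ne0$. Let $F$ be the norm of $F_l$ under $Y_{\mathbf n}\to(\mathbf P^e)^m$. It is a non-zero form of multidegree $((\deg Y)^md_i)$. Bounding it on unit polydiscs by (6.2), we get $h(F)=o(T)$. Moreover, $F_l$ divides $F$ in the local ring at $\mathbf x$.

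Suppose that $F_l$ has index at least $\iota$ at $\mathbf x$. Proposition 6.2 then gives, for some $i$, a non-zero form in $X_0,\dots,X_e$, of degree bounded independently of $\mathbf n,s,N$ and of height $o(h_{n_i})$, which vanishes at $x_{n_i}$.

On the other hand, let $\eta_n$ be the least height of a non-zero form in $X_0,\dots,X_e$ of that bounded degree vanishing at $x_n$. Then $\lim\eta_n/h_n>0$, since $X_1/X_0,\dots,X_e/X_0$ are algebraically independent over $k$. This is a contradiction. So the index is less than $\iota$.

*The product formula.* Let $\tau$ realize the index of $F_l$, and let $\partial^\tau$ denote the corresponding Taylor coefficient at $\mathbf x$. By Leibniz' rule, $(\partial^\tau F_j)_j$ is a non-zero vector representing $u(\mathbf x)$.

We estimate this vector with Lemma 6.3, using the expression $F_{j,v}$ at $v\in S$ and the expression $F_j$ elsewhere. The binomial factors and the number of terms contribute $o(T)$ in total, at the archimedean places only. Apart from this error, $\log\max_j|\partial^\tau F_j|_v$ is at most
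$$\log|\mathbf a|_v+\sum_i|\tau_i|\log R_{n_i,v}+\begin{cases}-\beta_vT+o(T)&(v\in S),\\ \sum_id_i\log\max_j|(X_j/X_0)(x_{n_i})|_v&(v\notin S).\end{cases}$$
Summing over $v$, we obtain
$$h(u(\mathbf x))/T\le m\gamma(L)-\sum_{v\in S}\beta_v+c_2\iota+o(1).$$
Compare this with (6.1) and let $\iota\to0$. ∎

## 7. The projection to the abelian variety

Let $a\in A(\Omega)$, and let $W$ be its Zariski closure over $k$. The next two lemmata are versions of the two theorems of [9] for subvarieties of small height. The first is also contained in a theorem of McQuillan, quoted in [14, §2].

We represent $H$ by a translation-invariant Kähler form. Rescaling the $i$-th tangent space by $s_i$ shows that, for subvarieties $Z_i\subset A$, an intersection number of $H_s$ and $M_s^-$ on $\prod_iZ_i$ equals $\prod_is_i^{2\dim Z_i}$ times its value at $s=(1,\dots,1)$. Note also that $M_s^-$ and $4H_s-M_s^-$ are nef.

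**Lemma 7.1.** *There is an abelian subvariety $B\subset A$ over $K$ such that $W$ is a fibre of $A_k\to(A/B)_k$.*

**Proof:** The identity component $B$ of the stabilizer of $W$ is defined over $K$, by the rigidity of abelian subvarieties. Dividing by $B$, we may assume that the stabilizer is finite. We must show that $e=\dim W$ is zero.

Suppose that $e>0$, and let $m=\dim A+1$. No non-zero invariant vector field is tangent to $W_n$. So we can choose smooth points of $W_{n_1},\dots,W_{n_m}$ whose tangent spaces have zero intersection. At that tuple the curvature form of $M_s^-$ is positive. Therefore $(M_s^-)^{me}\cdot W_{\mathbf n}\ge\prod_is_i^{2e}$.

Siu's inequality [12, Theorem 2.2.15] now gives
$$\mathrm{vol}(\lambda M^-_s-H_s)\ge\big(\lambda^{me}-O(\lambda^{me-1})\big)\prod_is_i^{2e}.$$
For large $\lambda$, Proposition 6.1 applies with $E=-H$, $S=\emptyset$, and $L$ a large multiple of $H$. It gives $\gamma(H)\le0$. So $a\in A(k)$, contrary to $e>0$. ∎

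Put $b=\dim W$ and $\chi=h^0(B,H)$. Let $\mathcal Q$ be the matrix of the form $\sum_{i<m}(z_i-z_{i+1})^2$. The product of its non-zero eigenvalues is $m$. So Riemann–Roch gives, for rational $c>0$,
$$h^0\big(W_{\mathbf n},N(cH_s+\lambda M_s^-)\big)=\chi^m\det(c+\lambda\mathcal Q)^b\prod_id_i^b,\qquad\det(c+\lambda\mathcal Q)\sim cm\lambda^{m-1}\tag{7.1}$$
as $\lambda\to\infty$.

**Lemma 7.2.** *Every $\nu_v$ is trivial on $k(W)$.*

**Proof:** We may assume that $b\ge1$ and that $\nu_v(\theta_j/\theta_0)\ge0$ for all $j$. If the assertion fails, there is a form $\Psi$ of some degree $l$ in the $\theta_j$, non-zero on $W$, with $\beta=\nu_v(\Psi/\theta_0^l)>0$. Let $Z$ be its divisor. Take $m=b+1$, $E=H$, and an integer $t>m\gamma(H)/\beta$.

We require $\sigma\in H^0(W_{\mathbf n},ND)$ to vanish on the scheme $\prod_i(td_iZ_{n_i})$. Filtering by powers of $\Psi$ in each variable, we see that the number of conditions is at most
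$$t^m\prod_id_i\cdot h^0(Z_{\mathbf n},ND)\ \ll\ \lambda^{m(b-1)}\prod_id_i^b,$$
with a constant independent of $\lambda$. We have $m(b-1)<b(m-1)$. So by (7.1), for large $\lambda$, the solutions form a space of dimension $\gg\prod_id_i^b$.

Take $L=cH$ with $c$ large, and $X_0=\theta_0^c$. By the Künneth formula, each $\sigma u_j$ is a sum over $i$ of $\Psi(y_i)^{td_i}$ times a form in the $\theta_j$. So Proposition 6.1 applies with $S=\{v\}$ and $\beta_v=t\beta$. It gives $m\gamma(H)\ge t\beta$, a contradiction. ∎

## 8. Proof of Theorem 4

The sequence $(x_n)$ defines a point $x\in\mathbf P(\mathcal V)(\Omega)$. Let $W$ be the closure of $\pi(x)$ over $k$. By genericity, $K(A)\subset k(W)$. So part (i) follows from Lemma 7.2.

In part (ii), twisting $\mathcal V$ by $H$ adds $\gamma(H)$ to both sides. We may thus assume that $\mathcal V$ and $\mathcal V\cap U$ are generated by global sections. Let $a_v$ be the minimum of $\nu_v$ on $U$. Projecting $x$ to $\mathbf P(\mathcal V\cap U)$ lowers $\nu_v$ on $U$ by $a_v$, and it lowers $\gamma(\mathcal O(1))$ by at least $\sum_{v\in S}a_v$. So it suffices to treat $U=V$.

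After a further twist, global sections $X_0,\dots,X_p$ of $\mathcal V$ generate $\mathcal V$ and embed $\mathbf P(\mathcal V)$. We take for $X_0$ a general integer combination of them, so that $\nu_v(X_j/X_0)\ge0$ for all $j$ and all $v\in S$.

Let $Y$ be the closure of $x$ over $k$, and let $L=\mathcal O_Y(1)$. Let $q$, $\delta$ and $r(d)$ be the dimension, degree and Hilbert polynomial of the generic fibre of $\pi:Y\to W$. Put
$$\Lambda=\frac{\pi_*(L^{q+1})}{(q+1)\delta}\in\mathrm{Pic}(W)_{\mathbf Q}.$$
Fix a rational $\varepsilon\in(0,1)$, and take $E=L-\Lambda+\varepsilon H$.

The class $E$ need not be big. Nevertheless, $D=E_s+\lambda M_s^-$ has many sections. The proof combines the Morse inequalities with the law of large numbers, an idea that Demailly [7] used for jet differentials.

**Lemma 8.1.** *If $m$ is large, and $\lambda$ is large in terms of $m$, then*
$$h^0(Y_{\mathbf n},ND)\ge\tfrac12(\varepsilon m)^b\lambda^{b(m-1)}\chi^m\prod_id_i^b\,r(d_i).$$

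**Proof:** The case $b=0$ is clear, so let $b\ge1$. Volumes are birational invariants, so we may work on a resolution of $Y$. We spread it out to a smooth projective family $(Y_t)$ over a smooth, geometrically integral $K$-variety $\mathcal T$. The resolutions of the $Y_n$ are among its fibres.

Fix $t_0\in\mathcal T(\mathbf C)$. Let $\alpha\ge0$ be the Fubini–Study curvature form of $L$ on $Y_{t_0}$, and $\vartheta$ the invariant curvature form of $H$. At almost every $y\in Y_{t_0}$, the map $\pi$ is submersive and $\alpha$ is positive on the vertical tangent space. The $\alpha$-orthogonal complement of that space is identified with $\mathrm{Lie}\,B$. On it, $\alpha$ is given by a Hermitian matrix $a(y)\ge0$ of size $b$, in a $\vartheta$-orthonormal basis.

Give $Y_{t_0}$ the probability measure proportional to $\alpha^q\wedge\pi^*\vartheta^b$. For $c>0$, the function $\det(a+c)$ is integrable, because $(\alpha+c\,\pi^*\vartheta)^{q+b}$ is. So $a$ has an expectation $\bar a$. Integrating $\alpha^{q+1}$ against invariant forms of type $(b-1,b-1)$ shows that $\bar a$ is the invariant form representing $\Lambda$.

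Consider the curvature of $D$ at $(y_1,\dots,y_m)\in Y_{t_0}^m$, and rescale the $i$-th tangent space by $s_i$. The result is independent of $s$. It is the direct sum of the positive vertical forms and of
$$Q_\lambda(z)=\sum_i\big\langle(a_i-\bar a+\varepsilon)z_i,z_i\big\rangle+\lambda\sum_{i<m}|z_i-z_{i+1}|^2,\qquad a_i=a(y_i).$$
Let $\det_1Q$ be $\det Q$ if $Q$ has at most one negative eigenvalue, and $0$ otherwise. This is a continuous function of $Q$.

Demailly's Morse inequality [6] bounds the volume of a line bundle from below by the integral of the top power of its curvature over the points of index at most one. Here it gives
$$h^0(Y_{t_0}^m,ND)\ge\big(\mathbf E\,{\det}_1Q_\lambda-o(1)\big)\,\chi^m\prod_id_i^b\,r(d_i)\qquad(N\to\infty).\tag{8.1}$$

We first let $\lambda\to\infty$. In the variables $z_1$ and $\sqrt\lambda\,(z_{i+1}-z_i)$, the form $Q_\lambda$ tends to the direct sum of $\sum_i(a_i-\bar a+\varepsilon)$ and an identity matrix. Recall that $|\det(X-X')|\le\det(X+X')$ for Hermitian $X,X'\ge0$. Choosing a scalar $c\ge\bar a+\varepsilon$, we get
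$$\lambda^{-b(m-1)}|\det Q_\lambda|\le\prod_i\det(a_i+c+4).$$
Put $A_m=\frac1m\sum_ia_i$. By dominated convergence,
$$\lambda^{-b(m-1)}\,\mathbf E\,{\det}_1Q_\lambda\longrightarrow m^b\,\mathbf E\,{\det}_1(A_m-\bar a+\varepsilon).$$

We now let $m\to\infty$. By the law of large numbers, $A_m\to\bar a$ almost surely. Expand $\det(A_m+c)$ into mixed discriminants of the matrices $a_i+c$. The terms with distinct indices have expectation $\det(\bar a+c)$. The other terms form a fraction $O(1/m)$ of the total. Their expectations are bounded, since each is at most the product of $\det(1+a_i+c)$ over the distinct indices occurring in it. Hence $\mathbf E\det(A_m+c)\to\det(\bar a+c)$.

Fatou's lemma, applied to the non-negative function $\det_1(A_m-\bar a+\varepsilon)+\det(A_m+c)$, now gives
$$\liminf_{m\to\infty}\mathbf E\,{\det}_1(A_m-\bar a+\varepsilon)\ge\varepsilon^b .$$
So for $m$ and $\lambda$ as in the statement, the expectation in (8.1) exceeds $\frac23(\varepsilon m)^b\lambda^{b(m-1)}$.

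Finally, the normalized Morse integral on $\prod_iY_{t_i}$ is continuous in $(t_1,\dots,t_m)$ and independent of $s$. So the same bound holds on a neighbourhood of $(t_0,\dots,t_0)$. This neighbourhood contains a point at which each of the countably many numbers $h^0(ND)$ takes its generic value. By upper semicontinuity, the bound holds at every point of $\mathcal T^m$. ∎

We next bring in the weights. For $v\in S$, use the $\ell_{v,j}$ as coordinates on the generic fibre of $Y\to W$, and give $\ell_{v,j}$ the weight $c_{v,j}$. Choose a graded monomial order in which, for equal degrees, smaller weight means larger monomial. Take a Gröbner basis of the ideal of this fibre over $k(W)$.

Every product of $d$ forms $\ell_{v,j}$ is then a combination of standard monomials of at least the same weight. For large $d$ there are $r(d)$ standard monomials of degree $d$, and their total weight is a polynomial in $d$. So their mean weight is $(w_v+o(1))d$ for some real $w_v$.

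**Lemma 8.2.** *We have $\gamma(L)\ge\gamma(\Lambda)+\sum_{v\in S}w_v$.*

**Proof:** On the finite Gröbner basis, the monomial order is represented by an integer weight vector. So any chain of reductions of a monomial of degree $d$ has length $O(d)$. Hence a product of $d$ coordinates $X_j$ is a combination of standard monomials whose coefficients are polynomials of degree $O(d)$ in a fixed finite set $\Phi_0\subset k(W)^*$. These relations specialize to $Y_n$. In large degree the standard monomials remain a basis, because the Hilbert polynomial is preserved.

Expand $\sigma\in H^0(Y_{\mathbf n},ND)$ in products of standard monomials of degrees $d_1,\dots,d_m$. Locally on $W_{\mathbf n}$, the section $\sigma$ is a form in the $X_j$ with regular coefficients. So the coefficients of its expansion have poles of order $O(d_i)$ along a fixed divisor in the $i$-th factor. They can therefore be regarded as sections of $N(c_3H_s+\lambda M_s^-)$, where $c_3$ is independent of $m$ and $\lambda$.

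Call a product of standard monomials, of weights $p_1,\dots,p_m$, *bad* if $\sum_ip_i/d_i<m(w_v-\varepsilon)$. By Chebyshev's inequality, the proportion of bad products is at most $c_4/(\varepsilon^2m)$, with $c_4$ independent of $m$ and $\lambda$. We require the coefficients of all bad products to vanish, for all $v\in S$. By (7.1), for large $\lambda$ this imposes at most
$$\frac{|S|\,c_4}{\varepsilon^2m}\cdot2(c_3m)^b\lambda^{b(m-1)}\chi^m\prod_id_i^b\,r(d_i)$$
conditions. For large $m$, this is less than half the lower bound in Lemma 8.1. Fix such an $m$, and then $\lambda$. The solutions $\sigma$ form a space of dimension $\gg\prod_id_i^{\dim Y}$.

We apply Proposition 6.1 with the embedding given by $L+cH$, for $c$ large, and with first coordinate $X_0\theta_0^c$. The $G_i$ are then pull-backs of ample classes on $W$, and we take the $u_j$ to be pull-backs as well. So the expansion of $\sigma u_j$ contains no bad products.

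Let $\Phi$ consist of $\Phi_0$, the $\theta_j/\theta_0$, and the non-zero $\ell_{v,j}/X_0$. By Lemma 7.2, $\nu_v$ vanishes on the first two sets, while $\nu_v(\ell_{v,j}/X_0)\ge c_{v,j}$. Thus we may take $\beta_v=m(w_v-\varepsilon)$, and we obtain
$$\gamma(L)-\gamma(\Lambda)+\varepsilon\gamma(H)\ge\sum_{v\in S}(w_v-\varepsilon).$$
Now let $\varepsilon\to0$. ∎

**Lemma 8.3.** *We have $\gamma(\Lambda)+\sum_{v\in S}w_v\ge\mu_{\min}(V)$.*

**Proof:** Extend $\gamma$ to divisors on $W_{\bar k}$ by averaging over conjugates. This defines slopes on $V'=V\otimes\bar k(W)$. We first show that $\mu_{\min}(V')\ge\mu_{\min}(V)$.

By Lemma 7.1, $W$ is obtained by base change from the generic fibre of $A\to A/B$, which is defined over $k_0=K(A/B)\subset k$. The group $\mathrm{Aut}(\bar k/k_0)$ acts on $\mathrm{NS}(W_{\bar k})=\mathrm{NS}(B_{\bar K})$ through $\mathrm{Gal}(\bar K/K)$. The subgroup $\mathrm{Gal}(\bar k/k)$ already maps onto $\mathrm{Gal}(\bar K/K)$, since $K$ is algebraically closed in $k$.

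So $\gamma$, and with it the Harder–Narasimhan filtration of $V'$, is invariant under $\mathrm{Aut}(\bar k/k_0)$. This filtration therefore descends to $K(A)$. Its slopes are unchanged, as $W\to A$ is flat. This proves our claim.

We now use the tensor product theorem of Chen and Moriwaki [5, Chapters 5 and 7]. It states that over a field of characteristic zero, equipped with a family of non-archimedean absolute values satisfying the product formula, the minimal slope of a tensor product is at least the sum of the minimal slopes. We apply it to $\bar k(W)$, with the absolute values of the prime divisors $Z$, weighted by $\gamma(Z)$, and with one trivial absolute value for each $v\in S$. It follows that every non-zero quotient of $\mathrm{Sym}^dV'$ has slope at least $d\mu_{\min}(V)$.

For large $d$, the sheaf $\mathcal R_d=\pi_*L^{\otimes d}$ gives such a quotient. Its standard monomials form a basis adapted to the quotient filtration. Hence
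$$\frac{\gamma(\det\mathcal R_d)}{d\,r(d)}+\sum_{v\in S}w_v+o(1)\ge\mu_{\min}(V).$$
Riemann–Roch on the inverse image of a general complete intersection curve $\Gamma\subset W$ shows that
$$\deg(\mathcal R_d|_\Gamma)/(d\,r(d))\to\Lambda\cdot\Gamma .$$
The classes of such curves, for varying ample divisors, span the dual of $\mathrm{NS}(W)_{\mathbf R}$. So $\det\mathcal R_d/(d\,r(d))$ tends numerically to $\Lambda$, and the lemma follows. ∎

Lemmata 8.2 and 8.3 give $\gamma(L)\ge\mu_{\min}(V)$, which proves Theorem 4. ∎

## 9. A further question

Theorem 3 determines $\omega_d(\xi)$ in all cases, whereas we have computed $\omega_d^*(\xi)$ only under the hypotheses of Theorems 1 and 2. The two exponents can differ at algebraic points.

Take a curve of genus $2$ whose Jacobian has finitely many rational points, and let $\xi$ be a real Weierstrass point with irrational $x$-coordinate. All but finitely many points $P$ of degree at most $2$ have $x(P)\in\mathbf Q$. Near $\xi$, the distance from $P$ to $\xi$ is comparable to $|x(P)-x(\xi)|^{1/2}$. Roth's Theorem then gives $\omega_2(\xi)=2$ and $\omega_2^*(\xi)=1$.

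Is $\omega_d^*(\xi)$, like $\omega_d(\xi)$, always attained within a single linear system?
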